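\documentclass[11pt,reqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{lemma}[Theorem]{Lemma}
\newtheorem{corollary}[Theorem]{Corollary}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\K}{\mathcal{K}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\diag}{\operatorname{diag}}

\begin{document}
\title{The Sharp Threshold for Random Sampling\\
of Sparse Trigonometric Polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A trigonometric polynomial with $M$ non-zero coefficients among $D$ possible
ones is known to be recovered by Basis Pursuit from $CM\log D$ random samples.
We show that $(1+\delta)M\log(D/M)+O_\delta(M\sqrt{\log M}\log\log M)$ samples
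from the uniform distribution on the torus suffice. The dimension, the
frequencies, the support and the signs are arbitrary. A second theorem shows
that a generic polynomial is not recovered from $(1-\delta)M\log(D/M)$ samples.
Together they determine the threshold, including its constant, for
$\log^5D\le M\le D\exp(-(\log D)^{1/2+\eta})$. In particular, $o(M\log M)$
samples may suffice for any prescribed polynomial, which is false for sampling
on a grid. The proof combines the Hoeffding decomposition of a random null
vector with an inequality of Tur\'an--Nazarov type.
\end{abstract}

\section{Introduction}

Following the work of Cand\`es, Romberg and Tao \cite{CRT} on the discrete
Fourier transform, Rauhut \cite{Rauhut} proved that a trigonometric polynomial
with $M$ non-zero coefficients among $D$ possible ones is recovered by
$\ell^1$-minimization, with probability at least $1-\epsilon$, from
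\begin{equation}\label{old}
N\ge CM\log(D/\epsilon)
\end{equation}
samples at independent uniform points of $[0,2\pi]^d$. Much more is known for
Gaussian measurements. For real vectors and $M/D\to0$, recovery sets in at
about $2M\log(D/M)$ real measurements \cite{DT}.

In this paper we establish a law of the same precision for random sampling.
This is not only a matter of constants. On a cyclic group, $\log D$ cannot be
replaced by $\log(D/M)$, since a polynomial whose frequencies form a subgroup
may require $M\log M$ samples. On the torus that example disappears, but it
leaves a trace. With $o(M\log M)$ samples the columns belonging to the support
need not be well conditioned, and their conditioning is the starting point of
the usual proofs.

We prove two theorems. The first applies to every sparse polynomial. It replaces
$C\log D$ in (\ref{old}) by $(1+\delta)\log(D/M)$ plus a term of order
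$\sqrt{\log M}\log\log M$. The second treats polynomials with random support
and random phases, and shows that the leading term cannot be lowered for any set
of frequencies.

Let us describe the closest earlier work. Cand\`es and Plan \cite{CP} extended
bounds of order $M\log D$ to general incoherent measurements, see also
\cite[Chapter 12]{FR}. To our knowledge this order has remained the best one for
arbitrary support and signs. For simultaneous recovery of all sparse vectors
from discrete Fourier samples, the estimates of \cite{RV,HR} were recently
improved to $CM\log(2M)\log(2eD/M)$ by Burstein, Iosevich and Krause \cite{BIK}.
Their conclusion is stronger than ours, but their bound is never of smaller
order than $M\log D$. Chen et al.\ \cite{Chen} obtain recovery for $M\le cN$
when a fixed fraction of the rows of a bounded unitary matrix is sampled and the
support is \emph{random}. They point out that this fails in their model for
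prescribed supports. The tools that we borrow are credited where they are used.

Section \ref{sec_results} states the results and Section \ref{sec_proof} proves
them. Section \ref{sec_TN} supplies the proof of the inequality through which
the continuous nature of the torus enters.

\section{Description of the Main Results}\label{sec_results}

\subsection{The Setting}

We give $\T^d=[0,2\pi]^d$ the normalized Lebesgue measure and write $|B|$ for
the measure of a Borel set. Let $\Gamma\subset\Z^d$ be any set of $D$
frequencies, for example $[-q,q]^d\cap\Z^d$. For $c\in\C^\Gamma$ put
\[
f_c(x)=\sum_{k\in\Gamma}c_ke^{ik\cdot x}.
\]
For $T\subset\Gamma$ let $\Pi_T$ be the space of those $f_c$ with $c$ supported
in $T$. For $1\le M\le D$ let $\Pi_\Gamma(M)$ be the union of the $\Pi_T$ with
$|T|=M$. Sampling points $x_1,x_2,\dots$ are always independent and uniformly
distributed on $\T^d$. Basis Pursuit is the problem
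\begin{equation}\label{BP}
\min_{c'\in\C^\Gamma}\|c'\|_1\quad\mbox{subject to}\quad
f_{c'}(x_j)=f_c(x_j),\quad j=1,\dots,N.
\end{equation}
We say that $f_c$ is \emph{recovered} if $c$ is its unique solution. The letter
$C$ denotes absolute constants, which may change from line to line. Subscripts
indicate dependence on parameters.

\subsection{The Main Theorems}

We abbreviate
\[
\omega(M):=\sqrt{\log(3M)}\,\log\log(3M).
\]

\begin{Theorem}\label{thm_upper}
Let $\delta,\epsilon\in(0,1)$ and $f\in\Pi_\Gamma(M)$. If
\begin{equation}\label{new}
N\ge M\Big((1+\delta)\log\frac DM+C\,\omega(M)+C_\delta\log\frac2\epsilon\Big),
\end{equation}
then $f$ is recovered from $f(x_1),\dots,f(x_N)$ with probability at least
$1-\epsilon$.
\end{Theorem}

Since $\omega(M)=o(\log M)$, this contains (\ref{old}). For fixed $\epsilon$ it
is of smaller order whenever $M=D^{1-o(1)}$. For instance, if
$M=De^{-\sqrt{\log D}}$, then the oversampling factor $N/M$ drops from order
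$\log D$ to order $\sqrt{\log D}\log\log D$.

For the converse we call $f_c$ \emph{generic} if the support $T$ of $c$ is a
uniformly random $M$-element subset of $\Gamma$ and the phases $c_k/|c_k|$,
$k\in T$, are independent and uniform on the unit circle. Both are independent
of the sampling points. The moduli $|c_k|>0$ are arbitrary.

\begin{Theorem}\label{thm_lower}
Fix $\delta\in(0,1)$ and consider any sequence of triples $(\Gamma,M,N)$ with
\[
D\to\infty,\qquad M\ge\log^5D,\qquad\frac{\log(D/M)}{\log\log D}\to\infty,
\qquad N\le(1-\delta)M\log\frac DM .
\]
Then the probability that a generic polynomial is recovered tends to $0$.
\end{Theorem}

\begin{corollary}\label{cor}
Fix $\delta\in(0,1)$. Let $D\to\infty$, $M\ge\log^5D$ and
$\log(D/M)/\omega(D)\to\infty$. The probability of recovery tends to $1$ if
$N\ge(1+\delta)M\log(D/M)$, and to $0$ if $N\le(1-\delta)M\log(D/M)$. This holds
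for a generic polynomial, and also for the infimum of the probability over
$f\in\Pi_\Gamma(M)$.
\end{corollary}

Thus the worst case and the average case have the same threshold. For
$M=D^\alpha$ with $0<\alpha<1$ it is $(1-\alpha)M\log D$.

\section{Proof of the Main Results}\label{sec_proof}

For a finite list $X$ of points let $\F_Xh=(f_h(x))_{x\in X}$. Fix a set $T$ of
exactly $M$ frequencies containing the support of $c$. We write $h_T$ and
$h_{T^c}$ for the restrictions of $h\in\C^\Gamma$ to $T$ and
$\Gamma\setminus T$. Let $\sigma$ vanish off $T$ and satisfy $|\sigma_k|=1$ and
$c_k=\sigma_k|c_k|$ on $T$. Put
\[
\ell:=\log(eD/M),\qquad
\K_X:=\{h\in\C^\Gamma:\ \F_Xh=0,\ \|h_{T^c}\|_1\le1\}.
\]
A \emph{splitting} of $v\in\C^\Gamma$ is a pair $(u,r)$ such that $u_T=0$ and
$v-u-r$ lies in the range of $\F_X^*$. It remains a splitting when points are
added to $X$. If $(u',r')$ is a splitting of $r$, then $(u+u',r')$ is one of
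$v$. We use the following form of the duality argument of \cite{CRT}.

\begin{lemma}\label{lem_dual}
Suppose that $\K_X$ is bounded and that $\sigma$ has a splitting with
$\|u\|_\infty+\sup_{h\in\K_X}|\langle r,h\rangle|<1$. Then $f_c$ is recovered.
\end{lemma}
\begin{proof}
Let $h\ne0$ and $\F_Xh=0$. Then $h_{T^c}\neq0$ because $\K_X$ is bounded, and
$|\langle\sigma,h\rangle|=|\langle u+r,h\rangle|<\|h_{T^c}\|_1$. Hence
$\|c+h\|_1\ge\Re\langle\sigma,c+h\rangle+\|h_{T^c}\|_1>\|c\|_1$.
\end{proof}

The samples will be divided into three groups. The first two produce a
splitting with $\|u\|_\infty<1$ in which $\|r\|_2$ is a small multiple of
$\sqrt M$. Reducing $\|r\|_2$ to order one by the same method would cost
$M\log M$ samples. Instead we show that, after only about $M\omega(M)$ further
samples, $\K_X$ has width of order $M^{-1/2}$ in any prescribed direction. This
is the main part of the proof and occupies Sections \ref{sec_weights} and
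\ref{sec_null}.

\subsection{Construction of a splitting}

Let $X$ consist of $n=bM$ points. For $v$ with $\|v\|_2^2\le M$ and
$\|v\|_1\le2M$ consider
\[
z:=v-n^{-1}\F_X^*\F_Xv,\qquad
z_k=\frac1n\sum_{j=1}^n\big(v_k-f_v(x_j)e^{-ik\cdot x_j}\big).
\]
Bernstein's inequality in Hilbert space \cite{Pinelis} says that independent
centered vectors with $\|\xi_j\|\le U$ and $\sum\E\|\xi_j\|^2\le V$ satisfy
$\P(\|\sum\xi_j\|\ge t)\le2\exp(-t^2/(2V+2Ut))$. For the coordinates in a
non-empty set $\Lambda\subset\Gamma$ we may take $U=4|\Lambda|^{1/2}/b$ and
$V=|\Lambda|/b$. Therefore
\begin{equation}\label{bern}
\P\big(\|z_\Lambda\|_2\ge t|\Lambda|^{1/2}\big)
\le2\exp\Big(-\frac{bt^2}{2+8t}\Big).
\end{equation}
The next lemma is responsible for the leading constant.

\begin{lemma}\label{lem_first}
Let $0<\gamma\le1/10$ and $\eta,\epsilon\in(0,1)$. If $X$ consists of $bM$
points, where
\[
b\ge(1-6\gamma)^{-1}\log(D/M)+C_{\gamma,\eta}\log(2/\epsilon),
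\]
then with probability at least $1-\epsilon$ the vector $\sigma$ has a splitting
with $\|u\|_\infty\le1-\gamma$ and $\|r\|_2\le\eta\sqrt M$.
\end{lemma}
\begin{proof}
Take $v=\sigma$ and put $G=f_\sigma/M$, so that $|G|\le1$ and $\int|G|^2=1/M$.
Fix $J=J(\gamma)\ge3$ with $\cos(\pi/J)\ge1-\gamma$. For a $J$-th root of unity
$\zeta$ let
\[
\Psi_{k,\zeta}(x):=e^{2\Re(\zeta G(x)e^{-ik\cdot x})-|G(x)|^2}
=e^{-|G|^2}\sum_{p,q\ge0}
\frac{(\zeta G)^p(\overline{\zeta G})^q}{p!\,q!}\,e^{-i(p-q)k\cdot x}.
\]
The terms with $p=q$ add up to at most $1$. The integral of a term with $p\ne q$
is the Fourier coefficient at $(p-q)k$ of a function of $L^2$-norm at most
$M^{-1/2}/(p!q!)$. By Bessel's inequality,
$\int\Psi_{k,\zeta}\le1+\Delta_{k,\zeta}$ with
$\sum_k\Delta_{k,\zeta}^2\le e^4/M$. Hence there is a deterministic set
$\Lambda\supset T$ with $|\Lambda|\le(1+Je^4\gamma^{-2})M$ such that
$\int\Psi_{k,\zeta}\le1+\gamma/M$ for all $k\notin\Lambda$ and all $\zeta$. For
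these $k$,
\[
\E\exp\Big(-2b\Re(\zeta z_k)-\sum_j|G(x_j)|^2\Big)
=\Big(\int\Psi_{k,\zeta}\Big)^{bM}\le e^{\gamma b}.
\]
By Chernoff's inequality, $\Omega=\{\sum_j|G(x_j)|^2\le(1+\gamma)b\}$ has
probability at least $1-e^{-\gamma^2b/3}$. Summation over $\zeta$ gives
$\E[1_\Omega e^{2(1-\gamma)b|z_k|}]\le Je^{(1+2\gamma)b}$. As
$t_+^2\le e^{2(1-\gamma)bt}$ for real $t$ and $b\ge1$, we get
\[
\E\Big[1_\Omega\sum_{k\notin\Lambda}(|z_k|-1+\gamma)_+^2\Big]
\le JDe^{(1+2\gamma-2(1-\gamma)^2)b}\le JDe^{-(1-6\gamma)b}.
\]
Let $C_{\gamma,\eta}$ be large. By Markov's inequality and (\ref{bern}), with
probability at least $1-\epsilon$ both this sum and $\|z_\Lambda\|_2^2$ are at
most $\eta^2M/2$. Let $u_k$ be the point of the disc of radius $1-\gamma$
nearest to $z_k$ if $k\notin\Lambda$, let $u_\Lambda=0$, and put $r=z-u$.
\end{proof}

We reduce the remainder by the golfing scheme of Gross \cite{Gross}, repeating
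unsuccessful steps as in \cite{Gross,CP}. Only the excess over a threshold is
passed on to the next step, as in \cite{Chen}; compare also \cite{CT}.

\begin{lemma}\label{lem_golf}
There is an absolute constant $C_1$ with the following property. Let
$\gamma,\epsilon\in(0,1)$ and $v\in\C^\Gamma$. If $X$ has at least
$C_1M(\gamma\ell+\log(2/\epsilon))$ points, then with probability at least
$1-\epsilon$ the vector $v$ has a splitting with
$\|u\|_\infty\le C_1\|v\|_2/(\gamma\sqrt M)$ and $\|r\|_2\le\epsilon\|v\|_2$.
\end{lemma}
\begin{proof}
We first describe one step with $bM$ points, $b\ge20$. Normalize $\|v\|_2^2=M$.
Let $v'$ retain the entries of $v$ on $T$ and the $M$ largest other entries (all
of them if there are fewer). Then $\|v-v'\|_\infty\le1$ and $\|v'\|_1\le2M$.
Form $z$ from $v'$. By (\ref{bern}), $\P(\|z_T\|_2\ge\sqrt M/8)\le2e^{-b/192}$,
and $\P(|z_k|\ge t)\le2e^{-bt/10}$ for $t\ge1$. With $\tau=10(1+\ell/b)$,
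integration yields
\[
\E\sum_k(|z_k|-\tau)_+^2\le De^{-b-\ell}\le Me^{-b}.
\]
So this sum exceeds $M/64$ with probability at most $64e^{-b}$. Truncate
$z_{T^c}$ at radius $\tau$ as above and add $v-v'$ to the result to form $u$.
We obtain absolute constants $c_0,b_0>0$, with $b_0$ an integer and
$c_0b_0\ge2$, such that for $b\ge b_0$ a splitting with
\begin{equation}\label{step}
\|u\|_\infty\le11(1+\ell/b)\|v\|_2/\sqrt M,\qquad\|r\|_2\le\|v\|_2/4
\end{equation}
is found with probability at least $1-e^{-c_0b}$.

Now perform stages $\nu=1,\dots,I:=\lceil\log(2/\epsilon)\rceil$. In stage $\nu$
apply this step to the current remainder with
$b_\nu=b_0+\lceil2^{-\nu}\gamma\ell\rceil$, using fresh points until
(\ref{step}) holds. The final splitting has the asserted bounds, because
$\sum_\nu(1+2^\nu/\gamma)4^{1-\nu}\le8/\gamma$. Let $t_\nu$ count the failures
in stage $\nu$. Conditionally on the past,
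$\E e^{c_0b_\nu t_\nu/2}\le\sum_{t\ge0}e^{-c_0b_\nu t/2}\le e$. Hence
$\sum b_\nu t_\nu\le2c_0^{-1}(I+\log(1/\epsilon))$ with probability at least
$1-\epsilon$. Together with $\sum b_\nu\le\gamma\ell+(b_0+1)I$ this bounds the
number of points used.
\end{proof}

\subsection{Construction of weights}\label{sec_weights}

For $f\in\Pi_T$ and any $m$ points one has $\sum_j|f(x_j)|^2\le mM\int|f|^2$,
and the factor $m$ is attained when the points coincide. Our aim is to lower it
to about $\sqrt m$ by a weight which is small where the points cluster, and
which drops by at most a constant factor when a point is added. The following
inequality of Nazarov's type limits the price of such a weight. It is proved in
Section \ref{sec_TN}.

\begin{lemma}\label{lem_TN}
If $B\subset\T^d$, $|B|\le1/3$ and $f\in\Pi_T$, then
$\int_{B^c}|f|^2\ge\frac12e^{-CM|B|}\int|f|^2$.
\end{lemma}

Let $a(x)=(e^{-ik\cdot x})_{k\in T}$ and $A(w)=\int w\,aa^*$ for a weight $w$.
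The next lemma adapts the reweighting argument of Cohen et al.\ \cite{Cohen}.

\begin{lemma}\label{lem_lewis}
If $|B|\le1/8$, there is a function $W_B:\T^d\to[0,1]$ that vanishes on $B$,
equals $1$ outside a set of measure at most $2|B|$, and for which
\[
a_B(x):=W_B(x)^{1/2}A(W_B)^{-1/2}a(x)
\]
satisfies $\|a_B(x)\|_2^2\le2M$ for all $x$. Moreover $\int a_Ba_B^*=I$ and
$W_\emptyset=1$.
\end{lemma}
\begin{proof}
Put $w_0=1_{B^c}$, $Q_\nu=a^*A(w_\nu)^{-1}a$ and
$w_{\nu+1}=\min\{w_0,2M/Q_\nu\}$. By induction the $w_\nu$ decrease, so the sets
$E_\nu=\{x\notin B:Q_\nu(x)>2M\}$ increase. As $A(w_\nu)\le I$ we have
$Q_\nu\ge M$. Thus
\[
M=\int w_\nu Q_\nu\ge\int w_{\nu+1}Q_\nu\ge2M|E_\nu|+M(1-|B|-|E_\nu|),
\]
that is, $|E_\nu|\le|B|$. Since $w_{\nu+1}=1$ off $B\cup E_\nu$, all the
matrices are invertible, also in the limit. The pointwise limit $W_B=\lim w_\nu$
has the required properties.
\end{proof}

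\begin{lemma}\label{lem_weights}
Let $m\ge2$ be an integer with $32\sqrt m\le M$, and let $L=C_2\sqrt m\log m$
with a suitable absolute constant $C_2\ge2$. To every index set $S$ with
$|S|\le m$ one can assign a weight $w_S:\T^d\to[0,e^L]$, depending measurably on
$(x_j)_{j\in S}$ and on no other points, such that $w_\emptyset=1$ and
\begin{equation}\label{key}
\sum_{j\in S}w_{S\setminus\{j\}}(x_j)|f_h(x_j)|^2
\le LM\int w_S|f_h|^2+e^L\|h_{T^c}\|_1^2
\end{equation}
for all $h\in\C^\Gamma$ and all positions of the points.
\end{lemma}

The proof uses the perceptron argument \cite{Novikoff} as a sample compression
scheme \cite{LW}. It then averages over all short descriptions, in the manner of
the exponential mechanism \cite{MT}.

\begin{proof}
\emph{Step 1: codes.} A \emph{code} over $S$ is a possibly empty sequence of
blocks. Each block is a non-empty sequence of pairs
$(j,\zeta)\in S\times\{\pm1,\pm i\}$, and the total number of pairs is at most
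$\sqrt m$. There are at most $H:=(9m)^{\sqrt m}$ codes.

A code $\kappa$ determines a set $B$ as follows. Start from $B=\emptyset$ and
read the blocks in order. For a block of $t$ pairs let $\psi$ be the sum of the
vectors $\zeta a_B(x_j)$ over its pairs. If $\|\psi\|_2^2\le4Mt$, add the set
$\{x:|\langle\psi,a_B(x)\rangle|\ge M\}$ to $B$; otherwise do nothing. The added
set has measure at most $\|\psi\|_2^2/M^2\le4t/M$. Thus
$|B|\le4\sqrt m/M\le1/8$ throughout.

For the final set $B$ put $W_\kappa=W_B$ and
$\beta(\kappa,S)=M^{-1}\|\sum_{j\in S}a_B(x_j)a_B(x_j)^*\|$, with the operator
norm. Then $\beta(\kappa,S)\le2m$, and for $f\in\Pi_T$ we have
\begin{equation}\label{two}
\sum_{j\in S}W_\kappa(x_j)|f(x_j)|^2\le\beta(\kappa,S)M\int W_\kappa|f|^2,
\qquad\int W_\kappa|f|^2\ge e^{-C\sqrt m}\int|f|^2,
\end{equation}
the latter by Lemma \ref{lem_TN}.

\emph{Step 2: some code has $\beta(\kappa,S)\le L_0:=8\sqrt m(1+\log m)$.}
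Begin with the empty code. If the current code has $\beta>L_0$, there is a unit
vector $\varphi$ with $\sum_{j\in S}|\langle\varphi,a_B(x_j)\rangle|^2>L_0M$.
Order these terms by size and compare with the harmonic series. This gives a
non-empty set $I\subset S$ with
\[
|\langle\varphi,a_B(x_j)\rangle|^2\ge\tau:=8\sqrt m\,M/|I|,\qquad j\in I.
\]
In particular $x_j\notin B$ for $j\in I$. Choose $\zeta_j\in\{\pm1,\pm i\}$ so
that $y_j=\zeta_ja_B(x_j)$ satisfies
$\Re\langle\varphi,y_j\rangle\ge\sqrt{\tau/2}$. Starting from $\psi=0$, add some
$y_j$ to $\psi$ as long as there is $j\in I$ with
$\Re\langle\psi,y_j\rangle<M$. Each addition increases $\|\psi\|_2^2$ by at most
$4M$, so after $t$ additions
\[
t^2\tau/2\le\|\psi\|_2^2\le4Mt.
\]
Hence the procedure stops with $t\le|I|/\sqrt m$. Append the pairs $(j,\zeta_j)$
that were used as a new block. The new set $B$ contains all $x_j$, $j\in I$.
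Successive sets $I$ are therefore disjoint, and the total length never exceeds
$|S|/\sqrt m\le\sqrt m$. After finitely many blocks we must have $\beta\le L_0$.

\emph{Step 3: averaging.} Define
\[
w_S:=\sum_{\kappa\text{ over }S}2^{-\beta(\kappa,S)}W_\kappa .
\]
All operations so far are measurable in the points. Clearly $w_\emptyset=1$ and
$w_S\le H$. A code over $S\setminus\{j\}$ is also a code over $S$, with the same
$W_\kappa$, and $\beta(\kappa,S)\le\beta(\kappa,S\setminus\{j\})+2$.
Consequently
\begin{equation}\label{lip}
w_{S\setminus\{j\}}\le4w_S .
\end{equation}
Let $f\in\Pi_T$. Separating the codes with $\beta\le L_1$ from the others, we
get from (\ref{two})
\[
\sum_{j\in S}w_S(x_j)|f(x_j)|^2\le L_1M\int w_S|f|^2+2mH2^{-L_1}M\int|f|^2 .
\]
By Step 2 and (\ref{two}), $\int w_S|f|^2\ge2^{-L_0}e^{-C\sqrt m}\int|f|^2$. For
a suitable $L_1=C\sqrt m\log m$ it follows that
\begin{equation}\label{onT}
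\sum_{j\in S}w_S(x_j)|f(x_j)|^2\le(L_1+1)M\int w_S|f|^2 .
\end{equation}

\emph{Step 4: frequencies outside $T$.} Write $f_h=f+g$ with $f\in\Pi_T$ and
$g\perp\Pi_T$, so that $\|g\|_\infty\le\|h_{T^c}\|_1$. Let $\|\cdot\|_\kappa$ be
the norm of $L^2(W_\kappa)$. Since $\int g\bar f=0$,
\[
\|f\|_\kappa^2=\int W_\kappa f_h\bar f+\int(1-W_\kappa)g\bar f
\le\|f_h\|_\kappa\|f\|_\kappa+(8\sqrt m/M)^{1/2}\|g\|_\infty\|f\|_2 .
\]
With (\ref{two}) this gives
$\|f\|_\kappa\le\|f_h\|_\kappa+e^{C\sqrt m}M^{-1/2}\|g\|_\infty$. Squaring and
summing over the codes, we obtain
\[
M\int w_S|f|^2\le2M\int w_S|f_h|^2+He^{C\sqrt m}\|g\|_\infty^2 .
\]
By (\ref{lip}), the left side of (\ref{key}) is at most
$8\sum_{j\in S}w_S(x_j)|f(x_j)|^2+8mH\|g\|_\infty^2$. Now (\ref{onT}) and the
last display prove (\ref{key}) if $C_2$ is large enough.
\end{proof}

\subsection{Analysis of random null vectors}\label{sec_null}

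For $R\ge1$ we write $R\xrightarrow{n}R'$ if the following holds. Whenever $h$
is a measurable function of $X=(x_1,\dots,x_n)$ with $h\in\K_X$ and
$M\|h\|_2^2\le R$ for all $X$, then $M\|\E h\|_2^2\le R'$. These relations can
be composed:
\[
R\xrightarrow{n}R'\quad\mbox{and}\quad R'\xrightarrow{n'}R''
\qquad\mbox{imply}\qquad R\xrightarrow{n+n'}R''.
\]
Indeed, the average of $h$ over the first $n$ points belongs to $\K_{X'}$, where
$X'$ consists of the other $n'$ points, because $\K_{X'}$ is closed and convex.

\begin{lemma}\label{lem_contract}
{\rm(a)} For all $R\ge1$ and $n\ge1$ we have $R\xrightarrow{n}17M(R+\ell)/n$.

{\rm(b)} There is an absolute constant $m_*$ such that, for integers $m\ge m_*$
with $32\sqrt m\le M$, we have $e^m\xrightarrow{n}e^{m/2}$ for some
$n\le CM(1+\ell/m)\sqrt m\log m$.
\end{lemma}
\begin{proof}
Let $\E_j$ denote integration in $x_j$. The Hoeffding components of $h$ (see
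\cite{ES}) are
\[
h^S:=\prod_{j\in S}(I-\E_j)\prod_{j\notin S}\E_j\,h,
\qquad S\subset\{1,\dots,n\}.
\]
The component $h^S$ depends only on $(x_j)_{j\in S}$. We have $h^\emptyset=\E h$
and $\sum_S\E\|h^S\|_2^2=\E\|h\|_2^2\le R/M$. Write $f^S=f_{h^S}$. If
$j\notin S$, then $h^S+h^{S\cup\{j\}}$ is obtained from $h$ by operations in the
variables other than $x_j$. These preserve the equation $f_h(x_j)=0$, so
\begin{equation}\label{ladder}
f^{S\cup\{j\}}(x_j)=-f^S(x_j),\qquad j\notin S.
\end{equation}

Put $V_\nu=\sum_{|S|=\nu}\E\|h^S_{T^c}\|_1^2$. We claim that
\begin{equation}\label{convex}
\sum_\nu s^\nu V_\nu\le(DR/M)^{2s},\qquad0<s\le1.
\end{equation}
Let $p=1+s$. The uniform convexity inequality
$\|y+y'\|_p^2+\|y-y'\|_p^2\ge2\|y\|_p^2+2s\|y'\|_p^2$, see \cite{BCL}, shows
that $t\mapsto\|y+ty'\|_p^2-st^2\|y'\|_p^2$ is convex. Compare its value at $1$
with its tangent at $0$, for $y=\E_jY$ and $y'=Y-\E_jY$, and integrate. For
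every bounded random vector $Y$ this gives
\[
\|\E_jY\|_p^2+s\,\E_j\|Y-\E_jY\|_p^2\le\E_j\|Y\|_p^2 .
\]
Applying this in each variable in turn, we get
$\sum_Ss^{|S|}\E\|h^S_{T^c}\|_p^2\le\E\|h_{T^c}\|_p^2$. With
$\vartheta=2s/(1+s)$, H\"older's inequality gives
$\|y\|_1^2\le D^\vartheta\|y\|_p^2$ and
$\|h_{T^c}\|_p^2\le\|h_{T^c}\|_1^{2-2\vartheta}\|h\|_2^{2\vartheta}
\le(R/M)^\vartheta$. As $DR/M\ge1$, the claim follows.

(a) By (\ref{ladder}) with $S=\emptyset$,
\[
n\|\E h\|_2^2=\sum_j\E|f^{\{j\}}(x_j)|^2
\le2M\sum_j\E\|h^{\{j\}}\|_2^2+2V_1\le2R+2V_1 .
\]
The choice $s=1/(\ell+\log R)$ in (\ref{convex}) gives
$V_1\le e^2(\ell+\log R)$, and (a) follows.

(b) Take the weights and the number $L$ of Lemma \ref{lem_weights}. Put $R=e^m$
and
\[
s=\frac m{8(m+\ell)},\qquad n=m+\lceil LM/s\rceil,\qquad
U_\nu=M\sum_{|S|=\nu}\E\int w_S|f^S|^2 .
\]
Then $U_0=M\|\E h\|_2^2$ and $U_m\le e^LR$. For $j\notin S$ the point $x_j$ is
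independent of $w_S$ and $f^S$. So for $\nu<m$ we obtain from (\ref{ladder}) and
(\ref{key})
\begin{align*}
\frac{n-\nu}M\,U_\nu
&=\sum_{|S|=\nu}\sum_{j\notin S}\E\,w_S(x_j)|f^S(x_j)|^2\\
&=\sum_{|S|=\nu+1}\E\sum_{j\in S}w_{S\setminus\{j\}}(x_j)|f^S(x_j)|^2
\le LU_{\nu+1}+e^LV_{\nu+1}.
\end{align*}
Thus $U_\nu\le sU_{\nu+1}+se^LV_{\nu+1}$. Iteration and (\ref{convex}) yield
\[
U_0\le e^L\big(s^mR+(DR/M)^{2s}\big)\le e^L(1+e^{m/4}).
\]
Since $L=o(m)$, this is at most $e^{m/2}$ for $m\ge m_*$.
\end{proof}

\begin{lemma}\label{lem_width}
For $\gamma\in(0,1)$ there is $R_\gamma\ge1$ with the following property. Let
$v\in\C^\Gamma$ and $\epsilon\in(0,1)$. If $X$ has at least
$M(C\gamma\ell+C\omega(M)+C_\gamma\log(2/\epsilon))$ points, then with
probability at least $1-2\epsilon$ the set $\K_X$ is bounded and
\[
\sup_{h\in\K_X}|\langle v,h\rangle|
\le\epsilon^{-1}(R_\gamma/M)^{1/2}\|v\|_2 .
\]
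\end{lemma}
\begin{proof}
We first find $R_\gamma$ such that, for every integer $t\ge1$,
\begin{equation}\label{chain}
2^tM^3\xrightarrow{n}R_\gamma\quad\mbox{for some }
n\le CM(\gamma\ell+\omega(M)+t).
\end{equation}
Applying Lemma \ref{lem_contract}(a) $t$ times with $34M$ points leads from
$2^tM^3$ to $M^3+\ell$. One more application, with
$\lceil(17+\gamma\ell)M\rceil$ points, leads to $M^3+34/\gamma$. This proves
(\ref{chain}) if $M$ is bounded in terms of $\gamma$. Otherwise there is a power
of two $m_1\le8\log M$ with $M^3+34/\gamma\le e^{m_1}$ and $32\sqrt{m_1}\le M$.
Fix a power of two $m_0=m_0(\gamma)\ge m_*$ such that the sum of
$m^{-1/2}\log m$ over the powers of two $m>m_0$ is at most $\gamma$. Apply Lemma
\ref{lem_contract}(b) with $m=m_1,m_1/2,\dots,2m_0$, or not at all if
$m_1\le m_0$. This leads to $e^{m_0}$ and uses at most
$CM(\omega(M)+\gamma\ell)$ points. So (\ref{chain}) holds, and by composition it
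persists for all larger $n$.

Put $Y=(R_\gamma M)^{1/2}/\epsilon$ and
\[
\K'_X=\{h\in\K_X:\|h_T\|_\infty\le Y\},\qquad
\rho(v)=\max_{h\in\K'_X}\Re\langle v,h\rangle
=\max_{h\in\K'_X}|\langle v,h\rangle| .
\]
On $\K'_X$ we have $M\|h\|_2^2\le2R_\gamma\epsilon^{-2}M^3$. The map
$X\mapsto\K'_X$ has compact graph, so a maximizer can be chosen measurably.
Applying (\ref{chain}) to it with $t=\lceil\log_2(2R_\gamma\epsilon^{-2})\rceil$
gives $\E\rho(v)\le(R_\gamma/M)^{1/2}\|v\|_2$ for every $v$.

If $\K_X\ne\K'_X$, then by scaling some $h\in\K'_X$ has $\|h_T\|_\infty=Y$. In
that case the coordinate vectors $e_k$ satisfy $\sum_{k\in T}\rho(e_k)\ge Y$.
This event has probability at most $(R_\gamma M)^{1/2}/Y=\epsilon$. Markov's
inequality for $\rho(v)$ completes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{thm_upper}}

Let $0<\gamma\le1/10$ and
$\eta=\min\{\gamma^2/(4C_1),\,\gamma/(2\sqrt{R_\gamma})\}$. With a first group
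of points, Lemma \ref{lem_first} gives a splitting of $\sigma$ with
$\|u\|_\infty\le1-\gamma$ and $\|r\|_2\le\eta\sqrt M$. With a second group,
apply Lemma \ref{lem_golf} to its remainder. The result is a splitting of
$\sigma$ with
\[
\|u\|_\infty\le1-3\gamma/4,\qquad\|r\|_2\le\epsilon\eta\sqrt M .
\]
With a third group, which is independent of $r$, apply Lemma \ref{lem_width} to
$v=r$. Since $\K_X$ shrinks when points are added, it is bounded for the full
sample, and $\sup_{h\in\K_X}|\langle r,h\rangle|\le\gamma/2$. By Lemma
\ref{lem_dual}, $f$ is recovered. The probability of failure is at most
$4\epsilon$, and the number of points needed is at most
\[
M\Big(\big((1-6\gamma)^{-1}+C\gamma\big)\log\frac DM+C\omega(M)
+C_\gamma\log\frac2\epsilon\Big).
\]
It remains to choose $\gamma$ small in terms of $\delta$ and to replace
$\epsilon$ by $\epsilon/4$. \qed

\subsection{Proof of Theorem \ref{thm_lower}}

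Write $\F=\F_X$. It suffices to find, with probability tending to $1$, a vector
$v$ with
\begin{equation}\label{goal}
\F v=\F\sigma,\qquad\|v\|_1<M.
\end{equation}
Indeed, $c+t(v-\sigma)$ is then feasible for (\ref{BP}) and has smaller norm
than $c$ for small $t>0$. Additional samples only help recovery, so we may take
$N=\lfloor(1-\delta)M\log(D/M)\rfloor$. Then $\theta:=N/M$ tends to infinity and
$\theta\le\log D$.

Fix $1<a<b<2$ with $(2ab-a^2)(1-\delta)\le1-\delta/2$ and put
\[
\mu=D^{-1}e^{(2ab-a^2)\theta},\qquad
\phi(z)=\frac{\mu}{1+e^{-a(z-2b\theta)}} .
\]
We have $M\mu\le(D/M)^{-\delta/2}$, so $M\mu$ tends to zero faster than any
power of $1/\log D$. Moreover $0\le\phi'\le a\phi$ and $|\phi''|\le a^2\phi$.
From $(1+y)^{-2}\ge1-2y^{(b-a)/a}$ for $y>0$ we get
\begin{equation}\label{phi}
e^{az}-2e^{bz-2b(b-a)\theta}\le De^{a^2\theta}\phi'(z)/a
\le De^{a^2\theta}\phi(z)\le e^{az}.
\end{equation}
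With $G=f_\sigma/M$ and $\xi_k(x)=2\Re(G(x)e^{-ik\cdot x})$ define
\[
Z_k=\sum_{j=1}^N\xi_k(x_j),\qquad h_k=\phi(Z_k),\qquad
S=\sum_{k\in\Gamma}h_k,\qquad S'=\sum_{k\in\Gamma}\phi'(Z_k).
\]
We show that $Mh/S'$ nearly solves (\ref{goal}), and then correct the error.

\medskip\noindent\emph{Step 1: the means of $S$ and $S'$.}
Khintchine's inequality with $p=\log D$ gives $\E\|G\|_4^p\le(p/M)^{p/2}$. So
with probability at least $1-1/D$,
\begin{equation}\label{flat}
\|G\|_4^2\le e^2M^{-1}\log D.
\end{equation}
In Steps 1 and 2 we fix $T$ and $\sigma$ satisfying (\ref{flat}). All estimates
are uniform in this choice.

By Bessel's inequality, all but at most $2M$ frequencies $k$ satisfy $k\notin T$
and $|\widehat{G^2}(2k)|\le\|G\|_4^2/\sqrt M$. For these $k$ we have
$\int\xi_k=0$, while $\int\xi_k^2-2/M$ and
$\int|\xi_k|^3\le8\|G\|_2\|G\|_4^2$ are both $O(M^{-3/2}\log D)=o(1/N)$. As
$|\xi_k|\le2$, it follows that $\E e^{tZ_k}=e^{t^2\theta+o(1)}$ for $t=a,b$. The
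other frequencies contribute $O(M\mu)$ to $S$ and $S'$. After division by
$e^{a^2\theta}$, the subtracted term in (\ref{phi}) has mean
$2e^{-(b-a)^2\theta+o(1)}\to0$. Therefore $\E S\to1$ and $\E S'\to a$.

\medskip\noindent\emph{Step 2: leaving out one point.}
Let $h_k^j$ and $g_k^j$ be the values of $\phi$ and $\phi'$ at $Z_k-\xi_k(x_j)$,
and let $S^j=\sum_kh_k^j$. These do not depend on $x_j$, and $h_k^j\le Ch_k$.
Taylor's formula gives
\[
h_k=h_k^j+g_k^j\xi_k(x_j)+O(h_k^j|G(x_j)|^2),\qquad
\phi'(Z_k)=g_k^j+O(h_k^j|G(x_j)|).
\]
Since $\xi_k(x)e^{ik\cdot x}=G(x)+\overline{G(x)}e^{2ik\cdot x}$, we find
\begin{align*}
S-S^j&=2\Re\Big(G(x_j)\sum_kg_k^je^{-ik\cdot x_j}\Big)+O(S^j|G(x_j)|^2),\\
f_h(x_j)-S'G(x_j)&=\sum_kh_k^je^{ik\cdot x_j}
+\overline{G(x_j)}\sum_kg_k^je^{2ik\cdot x_j}+O(S^j|G(x_j)|^2).
\end{align*}
Use $|G|\le1$, $\phi\le\mu$ and Parseval's identity in $x_j$. The second moments
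of either expression, summed over $j$, are then at most
\[
CN\mu\,\E S+CN\|G\|_4^4\,\E S^2=o(1)(1+\E S^2).
\]
The Efron--Stein inequality $\operatorname{Var}S\le\sum_j\E(S-S^j)^2$ now shows
that $\E S^2$ is bounded and $\operatorname{Var}S\to0$. Also $aS-S'\ge0$ has
mean $o(1)$. Hence, in probability,
\[
S\to1,\qquad S'\to a,\qquad\|\F(h-S'\sigma/M)\|_2\to0 .
\]
The same holds for $-\sigma$. From now on $T$ and $\sigma$ are random again. Put
\[
\tilde h=\tfrac12\big(h(\sigma)-h(-\sigma)\big),\qquad
\alpha=\tfrac12\big(S'(\sigma)+S'(-\sigma)\big),\qquad
y=\tilde h-\alpha\sigma/M .
\]
Then $\|\tilde h\|_1\le1+o(1)$, $\alpha\to a$ and $\|\F y\|_2\to0$ in
probability.

\medskip\noindent\emph{Step 3: the correction.}
Let $P$ be the orthogonal projection onto $(\ker\F)^\perp$. The vector
$v=M(\tilde h-Py)/\alpha$ satisfies $\F v=\F\sigma$. Since $a>1$ and
$\|Py\|_1^2\le D\|Py\|_2^2$, it remains to prove that $D\|Py\|_2^2\to0$ in
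probability. Let $P_0$ be the spectral projection of $\F^*\F$ for the interval
$(0,D/2)$. Then
\begin{equation}\label{three}
D\|Py\|_2^2\le2\|\F y\|_2^2+2\alpha^2D\|P_0\sigma/M\|_2^2
+2D\|P_0\tilde h\|_2^2 .
\end{equation}
The matrix $D^{-1}\F\F^*$ has unit diagonal, and its other entries have second
moment $1/D$. With the Frobenius norm we thus have
\[
\E\rank P_0\le4\,\E\|D^{-1}\F\F^*-I\|_F^2\le4N^2/D .
\]
As $\E\sigma\sigma^*=(M/D)I$, it follows that
$D\,\E\|P_0\sigma/M\|_2^2\le4\theta^2M/D\to0$.

For the last term in (\ref{three}) we use the restricted isometry theorem
\cite[Theorem 12.31]{FR}. It implies that, with probability tending to $1$,
every submatrix of $\F$ with at most $s=\lfloor N/(C\log^4D)\rfloor$ columns has
squared norm at most $2N$. Fix such an $X$, and fix $T$. Ordering the entries of
a non-negative vector $w$ by size and grouping them into blocks of length $s$,
we get
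\[
\|\F\diag(w)\F^*\|\le2N(\|w\|_\infty+\|w\|_1/s).
\]
For $w=1_T$ the right side is at most $CM\log^4D$. For $w_k=\phi'(Z_k)^2$ it is
at most $C\mu(1+S)\log^4D$. Since $Z=2M^{-1}\Re(\F^*\F\sigma)$, the Jacobian
matrix $J$ of $h$ with respect to the $M$ angles $\arg\sigma_k$ satisfies
\[
\|J\|^2\le CM^{-1}\mu(1+S)\log^8D .
\]
Let $\E_\sigma$ denote integration over these angles. The vector $\tilde h$ is
the odd part of $h-\E_\sigma h$, so the Poincar\'e inequality on $\T^M$ gives
\[
\E_\sigma\|P_0\tilde h\|_2^2\le\E_\sigma\|P_0J\|_F^2
\le C\rank(P_0)\,M^{-1}\mu(1+\E_\sigma S)\log^8D .
\]
The full expectation of $S$ is bounded, by Step 1 and because $S\le D$ when
(\ref{flat}) fails. Thus $\E_\sigma S$ and $DN^{-2}\rank P_0$ are bounded in
probability. So $D\,\E_\sigma\|P_0\tilde h\|_2^2$ is in probability of order at
most $M\mu\log^{10}D\to0$. All terms in (\ref{three}) therefore tend to zero in
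probability. \qed

\subsection{Proof of Corollary \ref{cor}}

We have $\omega(M)\le\omega(D)=o(\log(D/M))$. Apply Theorem \ref{thm_upper} with
$\delta/2$ and $\epsilon=2e^{-\omega(D)}$. This gives the first assertion
uniformly in $f$, and hence also for generic $f$. Since
$\omega(D)\ge\log\log D$, Theorem \ref{thm_lower} gives the second assertion for
generic $f$, and hence also for the infimum. \qed

\subsection{Remarks}

\begin{itemize}
\item[(a)] Theorem \ref{thm_upper} is false for samples from the grid
$2\pi\Z_D/D$ with $\Gamma=\{0,\dots,D-1\}$. This is the Dirac comb example of
\cite{CRT}. Let $M$ divide $D$ and let $T$ consist of the multiples of $D/M$. On
the grid, $\Pi_T$ is spanned by the indicators of $M$ cosets. If
$N\le(1-\delta)M\log M$, one of these is missed with probability tending to $1$.
Its indicator gives a null vector $h$ supported in $T$. For almost every choice
of phases, $\langle\sigma,h\rangle\ne0$ for all $M$ such vectors, and then $c$
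is not a minimizer. For $M=D^\alpha$ with $\alpha>1/2$, continuous sampling thus
has a strictly lower worst-case threshold than sampling on this grid.
\item[(b)] We have not been able to remove the term $\omega(M)$ from
(\ref{new}). It affects the leading order only if $\log(D/M)=O(\omega(D))$. In
particular, we leave open whether $CM\log(eD/M)$ samples suffice for all $M$.
\item[(c)] As in \cite{Rauhut}, the polynomial is fixed before the points are
drawn. We make no claim about simultaneous recovery of all of $\Pi_\Gamma(M)$.
The constants $C$ and $C_\delta$ produced by the proof are large, so the gain
over (\ref{old}) is asymptotic.
\end{itemize}

\section{More on the Tur\'an--Nazarov inequality}\label{sec_TN}

Inequalities of the form of Lemma \ref{lem_TN} on the circle are due to Nazarov
\cite{Naz2}, and we claim no novelty for the statement. We derive it here from
the standard Tur\'an--Nazarov inequality \cite{Naz1}. The latter says that a
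univariate trigonometric polynomial $p$ with $n$ non-zero terms satisfies
\begin{equation}\label{TN}
\|p\|_\infty\le(C/|E|)^{n-1}\sup_E|p|
\end{equation}
for every $E\subset\T$ of positive measure.

\begin{proof}[Proof of Lemma \ref{lem_TN}]
We first show that, with an absolute constant $A\ge2$,
\begin{equation}\label{remez}
\int_{B^c}|p|^2\ge e^{-An|B|}\|p\|_2^2\qquad
\mbox{for all }B\subset\T\mbox{ with }|B|\le2/3 .
\end{equation}
If $|B|>1/3$, apply (\ref{TN}) to
$E=\{t\notin B:|p(t)|^2\le6\int_{B^c}|p|^2\}$, which has measure at least $1/6$.
This proves (\ref{remez}) in that case and fixes $A$.

In general we may assume that the frequencies of $p$ lie in
$\{0,\dots,2^J-1\}$, and we use induction on $J$. For $J=0$ note that
$1-|B|\ge e^{-2|B|}$. For the induction step let $|B|\le1/3$. Split $p=p_0+p_1$
according to the parity of the frequencies, labelled so that the numbers of
terms satisfy $n_0\ge n_1$. Put $U=B\cup(B+\pi)$, $V=B\cap(B+\pi)$ and
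\[
\lambda=e^{-An|B|},\qquad x=e^{-An_1|U|},\qquad y=e^{-An_0|U|},\qquad
z=e^{-An_0|V|}.
\]
Then $y\le x$, and $\lambda^2\le xyz$ because $|U|+|V|=2|B|$. The sets $U,V$ and
the functions $|p_0|,|p_1|$ are $\pi$-periodic. After the substitution
$t\mapsto2t$ the induction hypothesis applies to them.

We have $\int_{U^c}|p|^2=\int_{U^c}(|p_0|^2+|p_1|^2)$. The set $U\setminus B$
contains exactly one point of each pair $\{t,t+\pi\}\subset U\setminus V$. On it
we use $|p|^2\ge2\alpha|p_0|^2-2\beta|p_1|^2$, which holds for $0\le\alpha<1/2$
and $\beta=\alpha/(1-2\alpha)$. This gives
\begin{align*}
\int_{B^c}|p|^2
&\ge(1-\alpha)\int_{U^c}|p_0|^2+\alpha\int_{V^c}|p_0|^2
+\int_{U^c}|p_1|^2-\beta\int_U|p_1|^2\\
&\ge\big((1-\alpha)y+\alpha z\big)\|p_0\|_2^2
+\big(x-\beta(1-x)\big)\|p_1\|_2^2 .
\end{align*}
We need both coefficients to be at least $\lambda$. If $y\ge\lambda$, take
$\alpha=0$. Otherwise $\lambda^2\le xyz$ implies $\lambda<xz$ and
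\[
0<\lambda-y\le\frac{\lambda}{xz}(xz-\lambda)<xz-\lambda\le z-\lambda .
\]
So $\alpha=(\lambda-y)/(z-y)$ lies in $(0,1/2)$, and it makes the first
coefficient equal to $\lambda$. The second is at least $\lambda$ precisely when
$(\lambda-y)(1-\lambda)\le(x-\lambda)(z-\lambda)$. This is true because
\[
(x-\lambda)(z-\lambda)-(xz-\lambda)(1-\lambda)=\lambda(1-x)(1-z)\ge0 .
\]
Thus (\ref{remez}) is proved.

Finally let $f\in\Pi_T$ and $B\subset\T^d$ with $|B|\le1/3$. Choose $\nu\in\Z^d$
such that the numbers $k\cdot\nu$, $k\in T$, are distinct. For each $u\in\T^d$
the polynomial $t\mapsto f(u+t\nu)$ has at most $M$ terms and the same
$L^2$-norm as $f$. The measure of $\{t:u+t\nu\in B\}$ has mean $|B|$ over $u$,
so it is at most $2|B|$ for a set of $u$ of measure at least $1/2$. Apply
(\ref{remez}) for these $u$ and integrate.
\end{proof}

\end{document}
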